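# Almost all finite $p$-groups with a given number of generators have no coprime automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helleloid and Martin proved that the automorphism group of almost every $d$-generator $p$-group of lower $p$-length at most $n$ is a $p$-group. In their theorem one of $p,d,n$ tends to infinity, the other two are fixed, and $d\ge5$ at least is required. We prove the statement uniformly in all three parameters for all $d,n\ge2$, except for $(d,n)=(2,2)$ and $(3,2)$, where it is false. For odd $p$ our error term is optimal up to the constant in the exponent. We also prove the statement for $d$-generator groups counted by order, for every $d\ge2$. For this we show that there are $p^{(d-1)m^2/2+o(m^2)}$ such groups of order $p^m$.

## 1. Introduction

Groups are counted up to isomorphism, and "$d$-generator" means that the minimal number of generators is exactly $d$. Call a finite $p$-group **bad** if its automorphism group is not a $p$-group.

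The lower $p$-series of $H$ is given by $H_1=H$ and $H_{i+1}=H_i^p[H_i,H]$. Let $r_{p,d,n}$ be the proportion of groups that are not bad among the $d$-generator $p$-groups with $H_{n+1}=1$. Let $\ell_j$ be the dimension of the degree $j$ part of the free Lie algebra of rank $d$, and put $d_n=\ell_1+\dots+\ell_n$.

### Previous results

Helleloid and Martin [HM, Theorem 1.1] proved that $r_{p,d,n}\to1$ in each of the following cases, with the other two parameters fixed:

- $d\to\infty$, if $n\ge2$;
- $n\to\infty$, if $d\ge5$;
- $p\to\infty$, if $n=2$ and $d\ge10$, or $n\ge3$ and $d\ge6$, or $n\ge10$ and $d\ge5$.

Their error terms have exponents of order $d_n$ for $n\ge3$, and of order $d$ for $n=2$. I know of no later extension of these ranges.

Mann [M, Question 9] asked the analogous question for groups counted by order. Recently Su and Xia [SX] and Li and Qiao [LQ] proved that almost all groups of order $p^m$ have lower $p$-length two. Together with the stabiliser estimates of [SX, §§2–3], this answers Mann's question. Those groups have about $2m/3$ generators, so these results say nothing about fixed $d$.

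For fixed $d$, the best bounds I know on the number $f_d(p^m)$ of $d$-generator groups of order $p^m$ are those of Jaikin-Zapirain [J] (see also [PSV, §4]):
$$\tfrac14(d-1)m^2+o(m^2)\le \log_p f_d(p^m)\le\tfrac12(d-1)m^2+o(m^2).$$

### New results

**Theorem A.** *There are absolute constants $c,C>0$ such that the following hold for all primes $p$ and all $d,n\ge2$.*

1. *If $(d,n)\ne(2,2),(3,2)$, then*
$$1-r_{p,d,n}\le C\,p^{-c\,d_{n-1}d_n}.$$
*In particular, $r_{p,d,n}\to1$ as $p+d+n\to\infty$ in any manner that avoids these two pairs.*
2. *If $p$ is odd, then $1-r_{p,d,n}\ge p^{-C\,d_{n-1}d_n}$.*
3. *We have $r_{p,2,2}=0$ for odd $p$, and $r_{p,3,2}\le C/p$.*

Let $s_{p,d,m}$ be the proportion of groups that are not bad among the $d$-generator groups of order $p^m$.

**Theorem B.** *Fix $d\ge2$. Put $\delta=\min\{(2d-3)/8,\ 1/2\}$ for odd $p$, and $\delta=\min\{(2d-3)/8,\ 1\}$ for $p=2$. As $m\to\infty$, uniformly in $p$,*
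$$1-s_{p,d,m}\le p^{-(\delta+o(1))m^2}.$$
*In particular, $s_{p,d,m}\to1$. Equality holds if $p$ is odd and $d\ge4$, and if $p=2$ and $d\ge6$.*

The proof of Theorem B uses the next result, which closes the gap between Jaikin-Zapirain's bounds.

**Theorem C.** *Fix $d\ge2$. As $m\to\infty$, uniformly in $p$,*
$$\log_p f_d(p^m)=\frac{d-1}{2}\,m^2+O_d\!\left(\frac{m^2}{\log\log m}\right).$$

Helleloid and Martin first show that most relation subgroups lie in the last layer of the lower $p$-series, and it is this step that needs $d\ge5$. We avoid it by counting directly the normal subgroups fixed by a coprime automorphism. Their method also shows that the action on the Frattini quotient is usually trivial; we do not claim this in the new ranges.

Descending one layer at a time is the idea of the $p$-group generation algorithm of Newman and O'Brien [O]. Counting normal subgroups through chains and through elementary abelian sections is standard; see [BS]. The use of the Cauchy–Frobenius lemma in Section 4 follows [HM].

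## 2. Preliminaries

Let $F$ be the free pro-$p$ group on $y_1,\dots,y_d$. All its subgroups are taken to be closed. For an open normal subgroup $K$, put
$$K^*=K^p[K,F],\qquad R(K)=K/K^*.$$
Put $F_1=F$, $F_{i+1}=F_i^*$, $P_i=F_i/F_{i+1}$, $V=P_1$ and $G=\mathrm{GL}(V)$. Let $L_j$ be the degree $j$ part of the free Lie algebra on $V$.

We use two standard facts; see [HM, §§2–3], [BK] and [HB, Chapter VIII]. They pass from the finite groups $F/F_{n+1}$ to $F$ by taking inverse limits.

**(F1)** The map $N\mapsto F/N$ identifies the $\mathrm{Aut}\,F$-orbits of open normal subgroups $N\le F_2$ with the finite $d$-generator $p$-groups. Every automorphism of $F/N$ lifts to $F$. The map $\mathrm{Aut}\,F\to G$ is onto, and its kernel is a pro-$p$ group acting trivially on every $P_i$. The group $F/N$ is bad exactly when the image in $G$ of the stabiliser of $N$ is not a $p$-group.

**(F2)** We have $[F_i,F_j]\le F_{i+j}$. The $G$-module $P_i$ has a filtration whose factors are $L_1,\dots,L_i$ in some order, so $\dim P_i=d_i$. For $i\ge2$, taking $p$th powers gives an injective $G$-homomorphism $P_i\to P_{i+1}$. For odd $p$ we may identify $P_i$ with $L_1\oplus\dots\oplus L_i$, so that the power map is inclusion and the commutator map $P_i\times V\to P_{i+1}$ is the Lie bracket.

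For $n\ge2$, the groups $F/N$ with $F_{n+1}\le N\le F_n$ therefore correspond to the $G$-orbits of subspaces of $P_n$. Their number is at least
$$p^{\lfloor d_n^2/4\rfloor}/|G|\ \ge\ p^{d_n^2/4-1/4-d^2}.\tag{1}$$

Let $\mathcal G$ be a set of representatives for the conjugacy classes of elements of $G$ of prime order different from $p$. These classes are determined by their characteristic polynomials, so $|\mathcal G|\le p^d$. By the profinite Schur–Zassenhaus theorem, each $g\in\mathcal G$ has a lift $\alpha_g\in\mathrm{Aut}\,F$ of the same order. We fix these lifts, and put $\alpha_1=1$.

**Lemma 1.** *Every bad $d$-generator group is isomorphic to $F/N$, where $N\le F_2$ is invariant under $\alpha_g$ for some $g\in\mathcal G$.*

*Proof.* After moving $N$ in its orbit, the image of its stabiliser contains some $g\in\mathcal G$. By Schur–Zassenhaus, the stabiliser contains a subgroup mapping isomorphically onto $\langle g\rangle$, and this subgroup is conjugate in $\mathrm{Aut}\,F$ to $\langle\alpha_g\rangle$. ∎

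### Invariant subspaces

Let $\theta$ be a linear map of an $\mathbb F_p$-space of dimension $D$. Over $\overline{\mathbb F}_p$, the nonzero numbers
$$a_{\lambda,j}=\dim\ker(\theta-\lambda)^j-\dim\ker(\theta-\lambda)^{j-1}$$
form a partition of $D$, which we call *the partition of $\theta$*. Its number of parts is the degree of the minimal polynomial. Put
$$\varphi(\theta)=\sum_{\lambda,j}\lfloor a_{\lambda,j}^2/4\rfloor,\qquad \nu(\theta)=\min_{\lambda\in\overline{\mathbb F}_p}\operatorname{rank}(\theta-\lambda).$$
The largest part is $D-\nu(\theta)$. For any invariant filtration, $\nu(\theta)$ is at least the sum of the values of $\nu$ on the factors.

**Lemma 2.** *The map $\theta$ has at most $8^Dp^{\varphi(\theta)}$ invariant subspaces. If $b$ is real and $0\le b\le\min\{\nu(\theta),D/2\}$, then*
$$\varphi(\theta)\le\frac{(D-b)^2+b^2}{4}=\frac{D^2}{4}-\frac{b(D-b)}2 .$$

*Proof.* For the first claim it suffices to treat one primary component. Let it belong to an irreducible polynomial of degree $e$ with root $\lambda$. Put $Q=p^e$ and $a_j=a_{\lambda,j}$. By Birkhoff's formula [HM, Theorem 6.1], the number of submodules with corresponding invariants $b_j$ is
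$$\prod_j\binom{a_j-b_{j+1}}{b_j-b_{j+1}}_QQ^{b_{j+1}(a_j-b_j)}.$$
Use $\binom ab_Q\le4Q^{b(a-b)}$ and sum over $0\le b_j\le a_j$. The total is at most $\prod_{a_j>0}4(a_j+1)Q^{\lfloor a_j^2/4\rfloor}$, and $4(a+1)\le 8^a$ for $a\ge1$.

For the second claim, let $\mu\le D-b$ be the largest part. If $\mu\ge D/2$, the sum of the squares of the parts is at most $\mu^2+(D-\mu)^2$. Otherwise it is at most $\mu D\le D^2/2$. Both bounds are at most $(D-b)^2+b^2$. ∎

### The layers $P_i$

Witt's formula $d^i=\sum_{j\mid i}j\ell_j$ gives
$$d^i-2d^{\lfloor i/2\rfloor}\le i\ell_i\le d^i.\tag{2}$$
Also $d_2=d(d+1)/2$ and $d_3=(2d+1)d_2/3$. For $d=2$, the numbers $d_1,\dots,d_8$ are $2,3,5,8,14,23,41,71$.

**Lemma 3.** *For $i\ge3$ we have $d_i\ge\frac85d_{i-1}$. Hence $d_2+\dots+d_n\le3d_n$.*

*Proof.* The values above cover $i=3$, and also $d=2$ with $i\le8$. In all other cases (2) gives
$$\ell_i/\ell_{i-1}\ge d(1-1/i)(1-2d^{-\lceil i/2\rceil})\ge 8/5.$$
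By induction, $d_i=d_{i-1}+\ell_i\ge\frac85(d_{i-2}+\ell_{i-1})=\frac85d_{i-1}$. ∎

For $g\in G$, write $\varphi_i(g)$ and $\nu_i(g)$ for the values of $\varphi$ and $\nu$ on $P_i$.

**Lemma 4.** *Let $1\ne g\in G$ and $i\ge2$.*

- (a) *If $g$ is not scalar, then $\nu_2(g)\ge\nu_1(g)+d-2\ge d-1$.*
- (b) *If $g$ is semisimple and not scalar, then $\nu_i(g)\ge(d_{i-1}+d-2)/2$.*
- (c) *If $g$ is scalar, then $\nu_2(g)=\min\{\ell_1,\ell_2\}$ and $\nu_3(g)\ge\ell_2$. Moreover, $\nu_i(g)\ge d_{i-1}/2$ unless $(d,i)=(2,3)$.*

*Proof.* Extend scalars to $\overline{\mathbb F}_p$.

(a) Choose $x$ with $x,gx$ independent, and a complement $W$ to their span in $V$. In $L_2=\Lambda^2V$ we have
$$(g-\lambda)(x\wedge w)\equiv-\lambda\,x\wedge w\pmod{gx\wedge V}.$$
So $g-\lambda$ is injective on $x\wedge W$ when $\lambda\neq0$, and this is also true for $\lambda=0$. Thus $\nu\ge d-2$ on $L_2$.

(b) If $0\ne x\in V$ and $j\ge2$, then $\operatorname{ad}x:L_j\to L_{j+1}$ is injective. Indeed, the centraliser of $x$ in the tensor algebra consists of the polynomials in $x$, and $x^j\notin L_j$.

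Take eigenvectors $x,y\in V$ with distinct eigenvalues $\xi,\eta$. Fix $j\ge3$ and $\lambda\ne0$. One of the eigenvalues $\lambda/\xi$ and $\lambda/\eta$, say the first, has multiplicity at most $\ell_{j-1}/2$ on $L_{j-1}$. Then $\operatorname{ad}x$ embeds the sum of the other eigenspaces of $L_{j-1}$ into $(g-\lambda)L_j$. Hence $\nu\ge\ell_{j-1}/2$ on $L_j$. With (a), this gives $\nu_i(g)\ge d-1+(d_{i-1}-d)/2$.

(c) The injectivity above gives $\ell_2\le\ell_3\le\cdots$. The element $g$ acts on $L_{j-1}$ and $L_j$ by different scalars. This gives the first two assertions and, for $i\ge4$,
$$\nu_i(g)\ge\nu_{i-2}(g)+\ell_{i-1}\ge\nu_{i-2}(g)+(d_{i-1}-d_{i-3})/2.$$
The last assertion follows by induction from $i=2$ and $i=3$. When $d=2$, replace the base case $i=3$ by $\nu_5(g)\ge\ell_2+\ell_4=4=d_4/2$. ∎

## 3. Counting by lower $p$-length

The key point is that, for a coprime automorphism, imposing relations never increases the multiplicity of a constituent of $R(K)$.

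**Lemma 5.** *Let $\alpha\in\mathrm{Aut}\,F$ have finite order prime to $p$. Let $K$ be an $\alpha$-invariant normal subgroup with $F_i\le K\le F_2$. Then $R(K)$ is isomorphic to an $\mathbb F_p\langle\alpha\rangle$-submodule of $P_i$.*

*Proof.* For $2\le j\le i$, let $U_j$ and $W_j$ be the images in $P_j$ of $K\cap F_j$ and $K^*\cap F_j$. Then $U_i=P_i$, $W_2=0$ and $F_{i+1}\le K^*$. In the Grothendieck group of $\mathbb F_p\langle\alpha\rangle$,
$$[R(K)]=\sum_{j=2}^i([U_j]-[W_j])=[P_i]-\sum_{j=2}^{i-1}([W_{j+1}]-[U_j]).$$
By (F2), the power map embeds $U_j$ in $W_{j+1}$. So each simple module occurs in $R(K)$ at most as often as in $P_i$. Now apply Maschke's theorem. ∎

**Proposition 6.** *For $g\in\mathcal G\cup\{1\}$, the number of $\alpha_g$-invariant normal subgroups $N$ with $F_{n+1}\le N\le F_2$ is at most*
$$2^{9d_n}\,p^{\varphi_2(g)+\dots+\varphi_n(g)}.$$

*Proof.* Put $N_i=NF_i$. Then $N_2=F_2$, $N_{n+1}=N$ and $N_i^*\le N_{i+1}\le N_i$. Given $N_i$, the subgroup $N_{i+1}$ corresponds to an invariant subspace of $R(N_i)$. By Lemmas 5 and 2 there are at most $8^{d_i}p^{\varphi_i(g)}$ of these. Multiply over $2\le i\le n$ and use Lemma 3. ∎

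### Proof of Theorem A(1) for $d\ge3$, $n\ge3$ and for $d=2$, $n\ge5$

For $g\in\mathcal G$, put $\Delta_n(g)=d_n^2/4-\sum_{i=2}^n\varphi_i(g)$. Lemma 1, Proposition 6 and (1) give
$$1-r_{p,d,n}\le2^{9d_n}\max_{g\in\mathcal G}p^{\,d^2+d+1/4-\Delta_n(g)}.\tag{3}$$
Clearly $\Delta_2\ge0$. If $n\ge3$ and $(d,n)\ne(2,3)$, Lemma 4 lets us take $b=d_{n-1}/2$ in Lemma 2. With Lemma 3, this gives
$$\Delta_n-\Delta_{n-1}\ge\frac{d_{n-1}(2d_n-3d_{n-1})}{8}\ge\frac{d_{n-1}d_n}{64}.\tag{4}$$

We check that the exponent in (3) is negative for the smallest $n$ in our range. We use Lemmas 2 and 4 and the fact that $\nu_i$ and $\varphi_i$ are integers.

- **$d=2$, $n=5$.** The numbers $\nu_2,\dots,\nu_5$ are at least $1,1,3,4$. So $\varphi_2,\dots,\varphi_5$ are at most $1,4,8,29$, and $\Delta_5\ge49-42=7$.
- **$d=3$, $n=3$.** Here $d_2=6$ and $d_3=14$. For scalar $g$ we have $\nu_2,\nu_3\ge3$, so $\varphi_2+\varphi_3\le4+32$. Otherwise $\nu_2\ge2$ and $\nu_3\ge4$, so $\varphi_2+\varphi_3\le5+29$. Thus $\Delta_3\ge13$.
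- **$d\ge4$, $n=3$.** Here $d_3\ge3d_2$ and $d_2\ge10$. By (4), $\Delta_3\ge3d_2^2/8\ge2d_2+1=d^2+d+1$.

By (4), $\Delta_n\ge d^2+d+1$ throughout the range. So for each fixed pair $(d,n)$ in the range, (3) is $O_{d,n}(p^{-3/4})$.

Moreover, (4) gives $\Delta_n\ge d_{n-1}d_n/64$ throughout the range, except possibly at $(2,5)$. Then (3) is at most $p^{12d_n-d_{n-1}d_n/64}$. For all but finitely many pairs $(d,n)$, this is at most $p^{-d_{n-1}d_n/100}$ for every $p$. The finitely many other pairs are covered by decreasing $c$ and increasing $C$. ∎

### Proof of Theorem A(2)

The element $-1\in G$ fixes every subspace of $L_n\le P_n$. Hence there are at least $p^{\lfloor\ell_n^2/4\rfloor-d^2}$ bad groups, where $\ell_n=d_n-d_{n-1}$. By Proposition 6 with $g=1$ and Lemma 3, the total number of groups is at most $2^{9d_n}p^{d_n^2/4+O(d_{n-1}^2)}$. The ratio is at least $p^{-O(d_{n-1}d_n)}$. ∎

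## 4. The remaining cases of Theorem A

It remains to treat $n=2$ and the pairs $(2,3)$ and $(2,4)$. For any single pair it suffices to prove $1-r_{p,d,n}=O(1/p)$, and in doing so we may assume that $p$ is odd.

Let $\operatorname{Fix}_n(g)$ be the number of $g$-invariant subspaces of $P_n$, and put $\Sigma_n=\sum_{g\ne1}\operatorname{Fix}_n(g)$. An orbit of subspaces with stabiliser $S\ne1$ contributes $|G|(1-1/|S|)\ge|G|/2$ to $\Sigma_n$. Hence
$$\#\{\text{bad groups }F/N\text{ with }F_{n+1}\le N\le F_n\}\le2\Sigma_n/|G|.\tag{5}$$

### 4.1. The case $n=2$, $d\ge4$

Put $D=d_2$. By (1) and (5),
$$1-r_{p,d,2}\le2\Sigma_2\,p^{-\lfloor D^2/4\rfloor}.$$
By Lemma 4, $\nu_2(g)\ge d-1$ for all $g\ne1$.

**Suppose $d\ge6$.** Lemma 2 gives
$$1-r_{p,d,2}\le2\cdot8^D\,p^{\,d^2+1/4-(d-1)(d^2-d+2)/4}.$$
The exponent of $p$ is less than $-1$, and it is asymptotic to $-d_1d_2/2$ as $d\to\infty$. This gives the required uniform bound.

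**Suppose $d=5$.** Here $\lfloor D^2/4\rfloor=56$. If $\nu_1(g)\ge3$, then $\nu_2(g)\ge6$ and $\varphi_2(g)\le29$. Otherwise $g$ is the sum of an $\mathbb F_p$-scalar and a matrix of rank at most 2. There are $O(p^{17})$ such elements, and those other than 1 have $\varphi_2(g)\le34$. Thus $\Sigma_2=O(p^{25+29}+p^{17+34})=O(p^{54})$.

**Suppose $d=4$.** Here $D=10$ and $\lfloor D^2/4\rfloor=25$. Let $e$ be the degree of the minimal polynomial of $g\neq1$ on $V$. The partition of $g$ on $P_2$ has at least $e$ parts.

The elements with $e\le2$ form $O(p^2)$ conjugacy classes. Each class has size $O(p^8)$, since the centraliser has dimension at least 8. If $e=3$, the partition on $V$ is $(2,1,1)$. Then $\nu_1(g)=2$, and $g$ is an $\mathbb F_p$-scalar plus a matrix of rank 2. If $e=4$, then $\nu_1(g)=3$. Lemma 4 now gives the following table.

| $e$ | number of $g$ | partition on $P_2$ | bound on $\varphi_2(g)$ |
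|---|---|---|---|
| $\le2$ | $O(p^{10})$ | all parts $\le7$ | 14 |
| 3 | $O(p^{13})$ | at least 3 parts, all $\le6$ | 11 |
| 4 | $O(p^{16})$ | at least 4 parts, all $\le5$ | 8 |

Hence $\Sigma_2=O(p^{24})$, as required.

### 4.2. The case $(d,n)=(2,3)$

By (1) there are at least $p^2$ groups. We show that $O(p)$ of them are bad. Here $L_2\cong\det$ and $L_3\cong V\otimes\det$. So if $g$ has eigenvalues $a,b$ on $V$, its eigenvalues on $P_3$ are
$$a,\quad b,\quad ab,\quad a^2b,\quad ab^2.$$

**Groups $F/N$ with $N\le F_3$.** By (5), it suffices to show that $\Sigma_3=O(p^5)$. Scalars $g\ne1$ have $\varphi_3\le4$ and contribute $O(p^5)$. There are $O(p^2)$ non-scalar elements with each characteristic polynomial, and they fall into three cases.

- If the five eigenvalues are distinct, then $\varphi_3=0$. The contribution is $O(p^4)$.
- If they take three or four values, then $\varphi_3\le2$. Their discriminant is a nonzero polynomial in $a+b$ and $ab$, so only $O(p)$ characteristic polynomials occur. The contribution is $O(p^5)$.
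- If they take at most two values, then two of $a,ab,ab^2$ agree, so $b^2=1$. Likewise $a^2=1$. Since $g$ is non-scalar on both $L_1$ and $L_3$, we have $\nu_3\ge2$ and $\varphi_3\le3$. The contribution is $O(p^5)$.

**Groups $F/N$ with $N\not\le F_3$.** We show that there are only $O(p)$ of these, bad or not. Put $K=NF_3$ and $U=K/F_3\le P_2$. Then $N$ corresponds to a subspace of $R(K)$. By (F2), $R(K)$ has the submodule $P_3/(U+[U,V])$, with quotient $U$.

Let $x,y$ be a basis of $V$, and put $z=[x,y]$. The group $\mathrm{SL}(V)$ is transitive on nonzero vectors and on nonzero linear forms. So we may assume that $U$ is one of the following.

| $U$ | $U+[U,V]$ | $\dim R(K)$ |
|---|---|---|
| $\langle y,x+z\rangle$ | $P_3$ | 2 |
| $\langle z\rangle$, $\langle x,z\rangle$, $P_2$ | $U\oplus L_3$ | 3 |
| $\langle x+z\rangle$ | $\langle x+z,\ [z,x],\ z+[z,y]\rangle$ | 3 |
| $\langle x\rangle$, $V$ | $U\oplus L_2$ | 4 |

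If $\dim R(K)=2$, there are only $O(p)$ subspaces. In the other cases we choose a subgroup of $G$ that fixes $U$, and let $S$ be its preimage in $\mathrm{Aut}(F/F_4)$. The number of $S$-orbits on subspaces of $R(K)$ is the average number of subspaces fixed by an element of $S$. It suffices to show that this average is $O(p)$.

If $\dim R(K)=3$, use the subgroup $\{\operatorname{diag}(a,1)\}$. In each case the eigenvalues on $R(K)$ are $1,a,a$. So $\varphi\le1$ when $a\ne1$, and $\varphi\le2$ when $a=1$. The average is $O(p)$.

If $\dim R(K)=4$, use the stabiliser of $\langle x\rangle$, with diagonal entries $a,b$. The eigenvalues on $R(K)$ are $a,b,a^2b,ab^2$. They are distinct, so that $\varphi=0$, outside a proportion $O(1/p)$ of $S$. We have $\varphi\le2$ unless the action on $R(K)$ is scalar. Since $L_3$ is a subquotient of $R(K)$, a scalar action forces the image in $G$ to be a scalar $a$ with $a=a^3$. Such elements form a proportion $O(p^{-3})$ of $S$ and have $\varphi\le4$. The average is again $O(p)$.

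### 4.3. The case $(d,n)=(2,4)$

By (1) there are at least $p^{12}$ groups. Let $F/N$ be bad, and put $K=NF_4$. Then $F/K$ is bad too. By §4.2, we may assume that $K$ is one of $O(p)$ fixed subgroups.

Let $S$ be the stabiliser of $K$ in $\mathrm{Aut}\,F$. For each prime $q\ne p$, fix a Sylow $q$-subgroup $S_q$ of $S$; it embeds in $G$. We have $|G|=p(p-1)^2(p+1)$ and $\gcd(p-1,p+1)=2$. Hence the nontrivial groups $S_q$ contain $O(p^2)$ elements altogether.

After conjugating in $S$, the subgroup $N$ is invariant under a nontrivial element $\alpha$ of some $S_q$. Lemma 4 gives $\nu_4\ge3$ for the image of $\alpha$ in $G$, so $\varphi_4\le8$. By Lemmas 5 and 2, $\alpha$ fixes $O(p^8)$ subspaces of $R(K)$. There are therefore $O(p^{1+2+8})=O(p^{11})$ bad groups. This completes the proof of Theorem A(1). ∎

### 4.4. Proof of Theorem A(3)

Let $p$ be odd. For $d=2$, the involution $\operatorname{diag}(-1,1)$ fixes the zero subspace of $P_2$ and every $U$ in the table of §4.2. Hence $r_{p,2,2}=0$.

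Let $d=3$, so that $P_2=V\oplus(V^*\otimes\det)$. An orbit whose stabiliser is a $p$-group contributes $|G|$ to the sum of $\operatorname{Fix}_2(g)$ over unipotent $g$. The unipotent elements are:

- the identity, with $\varphi_2=9$;
- $O(p^4)$ transvections, with partition $(4,2)$ and $\varphi_2=5$;
- $O(p^6)$ regular unipotent elements, with partition $(2,2,2)$ and $\varphi_2=3$.

The sum is $O(p^9)=O(|G|)$, so only $O(1)$ groups are not bad.

On the other hand, the elements $\operatorname{diag}(1,a,a^{-1})$ with $a\ne\pm1$ lie in $(p-3)/2$ conjugacy classes, each of size $|G|/(p-1)^3$. Each has three 2-dimensional eigenspaces on $P_2$, and so fixes $(p+3)^3$ subspaces. By the Cauchy–Frobenius lemma there are at least $(p-3)/2$ groups. Thus $r_{p,3,2}=O(1/p)$. ∎

## 5. Counting by order: the upper bound

Fix $g\in\mathcal G\cup\{1\}$ and put $\alpha=\alpha_g$. Its order $q$ is less than $p^d$. Let $\xi_1,\dots,\xi_d$ be the eigenvalues of $g$ on $V$, and suppose that exactly $v$ of them equal 1.

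Let $X$ be a finite $\alpha$-invariant section of $F$. Write $\mu_X(\lambda)$ for the total multiplicity of $\lambda\in\overline{\mathbb F}_p$ as an eigenvalue of $\alpha$ on the factors of an invariant series of $X$ with elementary abelian factors. By the Jordan–Hölder theorem this is well defined and additive in extensions.

Every $\alpha$-invariant open normal subgroup $N$ admits a chain of invariant normal subgroups
$$NF'=K_0>K_1>\dots>K_t=N,\tag{6}$$
in which $K_{i-1}^*\le K_i$ and each $K_{i-1}/K_i$ is a simple $\mathbb F_p\langle\alpha\rangle$-module.

The next lemma is an equivariant form of the bound on the Schur multiplier due to Gaschütz, Neubüser and Yen [GNY].

**Lemma 7.** *Let $N$ be an $\alpha$-invariant open normal subgroup, let $H=F/N$, and let $|H:H'|=p^a$. For all $\lambda$,*
$$\mu_{R(N)}(\lambda)\le d+\frac{d-1}{2}a+\sum_{j=1}^d\mu_{H'}(\lambda/\xi_j)-\mu_{H'}(\lambda).$$

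*Proof.* Take a chain (6). Since $[K_{i-1},F]\le K_i$, the group $[K_{i-1},F]/[K_i,F]$ is central in $F/[K_i,F]$. Likewise $F'/[K_0,F]$ is central in $F/[K_0,F]$. Commutation therefore induces $\alpha$-equivariant surjections
$$(K_{i-1}/K_i)\otimes V\to[K_{i-1},F]/[K_i,F],\qquad \Lambda^2(F/K_0)\to F'/[K_0,F].$$
If $F/K_0$ has invariants $p^{e_1},\dots,p^{e_d}$, then
$$\log_p|\Lambda^2(F/K_0)|=\sum_{i<j}\min\{e_i,e_j\}\le(d-1)a/2.$$
Since $K_0/N=H'$, it follows that $Y=F'/[N,F]$ is finite and
$$\mu_Y(\lambda)\le\frac{d-1}{2}a+\sum_j\mu_{H'}(\lambda/\xi_j).$$
Put $Z=(N\cap F')/[N,F]$. Then $Y/Z\cong H'$, so $\mu_Z=\mu_Y-\mu_{H'}$. The cokernel of the natural map $Z\to R(N)$ is a quotient of $N/(N\cap F')\le\mathbb Z_p^d$, so it has dimension at most $d$. ∎

**Proposition 8.** *The number of $\alpha$-invariant normal subgroups of index $p^m$ in $F$ is at most $p^{\gamma m^2+O(dm)}$, where*
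$$\gamma=\max\left\{\frac{2d-1}{8},\ \frac{v-1}{2}\right\}.$$

*Proof.* We count chains (6). Let $|F:K_0|=p^a$ and $b=m-a$. List the eigenvalues of $\alpha$ on $K_0/K_1,\ K_1/K_2,\dots$, factor by factor, as $\lambda_1,\dots,\lambda_b$. Each factor contributes one Frobenius orbit of distinct eigenvalues, so the list determines the isomorphism types of the factors.

Given $a$, there are at most $p^{da}$ choices for the subgroup $K_0/F'$ of $\mathbb Z_p^d$. There are at most $q^b\le p^{db}$ choices for the list. So, at a cost of $p^{O(dm)}$, we may fix $a$, $K_0$ and the list. We may assume $b>0$.

Given $K_{i-1}$, the subgroup $K_i$ is determined by a module homomorphism from $R(K_{i-1})$ to the prescribed simple module. The number of such homomorphisms is
$$\prod_\lambda p^{\mu_{R(K_{i-1})}(\lambda)},$$
where $\lambda$ runs over the eigenvalues on that simple module. Apply Lemma 7 to $K_{i-1}$, noting that $(F/K_{i-1})'=K_0/K_{i-1}$. Define
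$$E(\xi)=\#\{(s,u):1\le s<u\le b,\ \lambda_u=\xi\lambda_s\}.$$
Every pair counted by $E(1)$ involves two different factors. Hence the logarithm to base $p$ of the number of chains is at most
$$db+\frac{d-1}{2}ab+\sum_{j=1}^dE(\xi_j)-E(1).\tag{7}$$

Let $n_\lambda$ be the number of occurrences of $\lambda$ in the list, and put $\sigma=b^{-2}\sum n_\lambda^2\in[0,1]$. Then $E(1)=(\sigma b^2-b)/2$. We claim that, for $\xi\ne1$,
$$E(\xi)\le b^2\min\left\{\sigma,\ \frac14,\ \frac{1-\sigma}{2}\right\}.$$

The first bound follows from $E(\xi)\le\sum n_\lambda n_{\xi\lambda}$ and Cauchy–Schwarz. The third holds because the pairs counted have different entries. For the second, regard the counted pairs as the edges of a graph on $\{1,\dots,b\}$. A triangle $s<u<w$ would give $\xi\lambda_s=\lambda_w=\xi^2\lambda_s$, which is impossible. By Mantel's theorem, a triangle-free graph on $b$ vertices has at most $b^2/4$ edges. This proves the claim.

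It follows that $\sum_jE(\xi_j)-E(1)\le b/2+b^2\psi(\sigma)$, where
$$\psi(\sigma)=\frac{(v-1)\sigma}{2}+(d-v)\min\left\{\sigma,\ \frac14,\ \frac{1-\sigma}{2}\right\}.$$
The function $\psi$ is linear between consecutive points of $0,\frac14,\frac12,1$. Its values at these points are
$$0,\qquad\frac{2d-v-1}{8},\qquad\frac{d-1}{4},\qquad\frac{v-1}{2}.$$
So $\psi\le\gamma$. Since $(d-1)/2\le2\gamma$, the expression (7) is at most
$$\gamma(2ab+b^2)+O(dm)\le\gamma m^2+O(dm).\qquad∎$$

Taking $g=1$ gives $\gamma=(d-1)/2$. This recovers Jaikin-Zapirain's upper bound, which is the upper bound in Theorem C.

## 6. Counting by order: the lower bound

We find a section of $F$, spanning many layers, that is almost a free module. We then count its submodules.

For $T\ge1$, let
$$A=\mathbb F_p\langle X_1,\dots,X_d\rangle/J^T,$$
where $J$ is the ideal generated by the noncommuting variables $X_i$. Then $\dim A=1+d+\dots+d^{T-1}\le d^T$.

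**Lemma 9.** *Suppose that $k\ge T+2$ and $d^{2T}(T/k+2d^{-k/2})\le\frac12$. Then*
$$M=F_k/F_{k-1}^{\,p}F_{k+T}$$
*is a right $A$-module whose submodules are exactly its $F$-invariant subgroups. It has a free quotient of rank at least $\ell_k/2$.*

*Proof.* The group $B=F_{k-1}/F_{k+T}$ is abelian, since $2(k-1)\ge k+T$. By the injectivity in (F2), the kernel of its $p$th power map is exactly $P_{k+T-1}$. Hence $\dim B/B^p=d_{k+T-1}$. The group $M$ is the kernel of $B/B^p\to P_{k-1}$, so it is elementary abelian and
$$\dim M=d_{k+T-1}-d_{k-1}=\ell_k+\dots+\ell_{k+T-1}.$$

Let $X_i$ act on $M$ by $w\mapsto[w,y_i]$. The submodules are then the $F$-invariant subgroups. Since $p$th powers vanish in $M$, the submodule $MJ^j$ is the image of $F_{k+j}$. Thus $MJ^T=0$, and $M/MJ=F_k/F_{k-1}^{\,p}F_{k+1}$ has dimension $\ell_k$.

So $M\cong(E\otimes A)/Z$ for a vector space $E$ of dimension $\ell_k$ and a submodule $Z$. By (2), for $0\le j<T$,
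$$\ell_{k+j}\ge d^j\ell_k\,(1-T/k-2d^{-k/2}).$$
Therefore
$$\dim Z=\sum_{j<T}(d^j\ell_k-\ell_{k+j})\le d^T\ell_k\,(T/k+2d^{-k/2}).$$

Expand each vector of a basis of $Z$ in the monomial basis of $A$, with coefficients in $E$. Let $E_0\le E$ be the span of all these coefficients. Then $Z\le E_0\otimes A$ and
$$\dim E_0\le d^T\dim Z\le\ell_k/2.$$
So $M$ maps onto the free module $(E/E_0)\otimes A$. ∎

**Lemma 10.** *If $h\le u\le hT$, then $A^h$ has at least $p^{(d-1)(u-h)^2/2}$ submodules of codimension $u$.*

*Proof.* Take a vector space $W$ with basis $e_1,\dots,e_u$, and put $e_s=0$ for $s>u$. Define $e_sX_1=e_{s+h}$. For $2\le i\le d$, let $e_sX_i$ be any element of $\langle e_t:t\ge s+h\rangle$. This can be done in $p^{(d-1)\binom{u-h+1}{2}}$ ways. Since $u\le hT$, every choice makes $W$ an $A$-module.

Map the free generators $\varepsilon_1,\dots,\varepsilon_h$ of $A^h$ to $e_1,\dots,e_h$. For every choice, the elements $\varepsilon_sX_1^j$ with $s+jh\le u$ map to the basis vectors $e_{s+jh}$. So the map is onto, and its kernel determines the matrices of all the $X_i$ in this basis. Different choices therefore give different kernels. ∎

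### Proof of Theorem C

Only the lower bound remains. Let $m$ be large in terms of $d$, and put
$$T=\left\lfloor\tfrac13\log_d\log m\right\rfloor,\qquad h=\lceil m/T\rceil.$$
Let $k$ be least with $\ell_k\ge2h$. By (2), $k\ge\log_dh$ and $\ell_k=O_d(h)$. Since $d^{2T}\le(\log m)^{2/3}$, the hypotheses of Lemma 9 hold. So $M$ maps onto $A^h$.

Write $|F:F_k|=p^e$. By Lemma 3,
$$e=d_1+\dots+d_{k-1}=O(d_{k-1})=O(\ell_k)=O_d(m/T).$$
Hence $u=m-e$ satisfies $h\le u\le hT$ for large $m$.

Pulling back the submodules of Lemma 10 gives at least $p^{(d-1)(u-h)^2/2}$ normal subgroups of $F$ of index $p^m$. All of them lie in $F_k\le F_2$. A given group of order $p^m$ arises from at most $p^{dm}$ of them, since it receives only $p^{dm}$ homomorphisms from $F$. Thus
$$\log_pf_d(p^m)\ge\frac{d-1}{2}(m-e-h)^2-dm=\frac{d-1}{2}m^2-O_d(m^2/T).$$
None of the parameters depends on $p$. ∎

### Proof of Theorem B

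For $g\in\mathcal G$ we have $v\le d-1$. If $p=2$, then $v\le d-2$, because an eigenvalue other than 1 does not lie in $\mathbb F_2$. In both cases the constant of Proposition 8 satisfies $\gamma\le(d-1)/2-\delta$.

By Lemma 1 and the bound $|\mathcal G|\le p^d$, the number of bad $d$-generator groups of order $p^m$ is at most
$$p^{((d-1)/2-\delta)m^2+O(dm)}.$$
Dividing by $f_d(p^m)$ and applying Theorem C gives the inequality.

Suppose that $p$ is odd and $d\ge4$, so that $\delta=1/2$. For every $(d-1)$-generator group $H$ of order $p^{m-1}$, the group $H\times C_p$ is bad. By the Krull–Schmidt theorem, non-isomorphic groups $H$ give non-isomorphic products. Theorem C now gives
$$1-s_{p,d,m}\ge\frac{f_{d-1}(p^{m-1})}{f_d(p^m)}=p^{-(1/2+o(1))m^2}.$$

If $p=2$ and $d\ge6$, then $\delta=1$. The groups $H\times C_2\times C_2$ have automorphisms of order 3, and in the same way
$$1-s_{2,d,m}\ge\frac{f_{d-2}(2^{m-2})}{f_d(2^m)}=2^{-(1+o(1))m^2}.\qquad∎$$
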